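\documentclass[12pt]{amsproc}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pot}[1]{\langle #1\rangle}

\begin{document}

\title[Bethe Equation at $|q|=1$]{Bethe Equation at $|q|=1$, Unitarity,
and a Proof of the String Hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bethe equation of the spin $\frac12$ XXZ chain is studied in the critical
regime $|q|=1$. For $q$ not a root of unity we prove the string hypothesis of
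Takahashi and Suzuki in the thermodynamic limit. For any sequence of
eigenstates, every limiting distribution of the Bethe roots consists of
admissible strings obeying the Bethe--Takahashi equation, and of a part
uniform in the imaginary direction. In all but an exponentially small
proportion of the eigenstates, nearly all the roots form admissible strings
with exponentially small deviations. The last statement is also proved for
the XXX chain.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Background}

The periodic XXZ chain with $q=e^{i\gamma}$, $0<\gamma<\pi$, has the
hamiltonian
\begin{equation*}
H=\sum_{k=1}^L(\sigma^x_k\sigma^x_{k+1}+\sigma^y_k\sigma^y_{k+1}
+\cos\gamma\,\sigma^z_k\sigma^z_{k+1}).
\end{equation*}
An eigenstate with $M\le L/2$ down spins is described by Bethe roots
$w_1,\dots,w_M\in\C/i\pi\Z$, subject to
\begin{equation*}
\left(\frac{\sinh(w_j+i\gamma/2)}{\sinh(w_j-i\gamma/2)}\right)^L
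=-\prod_{k=1}^M\frac{\sinh(w_j-w_k+i\gamma)}{\sinh(w_j-w_k-i\gamma)}.
\end{equation*}
A {\em string} of length $n$, parity $v=\pm1$ and center $x\in\R$ is the
configuration
\begin{equation}\label{eq:string}
x+\frac{i\gamma}{2}(n+1-2j)+\frac{i\pi}{4}(1-v)\qquad 1\le j\le n.
\end{equation}
We say that $n$ roots form a string with deviation less than $\delta$ if they
lie within $\delta$ of these $n$ points. The type $(n,v)$ is
{\em admissible} if
\begin{equation}\label{eq:TS}
v\sin(k\gamma)\sin((n-k)\gamma)>0\qquad 1\le k\le n-1.
\end{equation}

Strings were introduced by Bethe \cite{Be} for the XXX chain. Takahashi and
Suzuki \cite{TS} proposed that in the critical regime the roots form strings
as $L\to\infty$, with lengths selected by the continued fraction of
$\pi/\gamma$. The form (\ref{eq:TS}) of their rule comes from the
normalizability of a single bound state on the infinite chain \cite{FZ}.
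The hypothesis leads to the {\em Bethe--Takahashi equation}
\begin{equation}\label{eq:BT}
\sigma_{n,v}(\rho_{n,v}+\rho^h_{n,v})
=a_{n,v}-\sum_{(m,v')}K^{vv'}_{n,m}*\rho_{m,v'}
\end{equation}
for the densities $\rho_{n,v}\ge0$ of string centers and $\rho^h_{n,v}\ge0$
of holes. Here and below, sums over types run over the admissible ones, and
\begin{gather*}
\sigma_{n,v}=\operatorname{sgn}(v\sin n\gamma),\qquad
a_{n,v}(x)=\frac1\pi\,\frac{v\sin n\gamma}{\cosh 2x-v\cos n\gamma},
\qquad a_{0,v}=0,\\
K^{v}_{n,m}=a_{|n-m|,v}+2a_{|n-m|+2,v}+\dots+2a_{n+m-2,v}+a_{n+m,v}.
\end{gather*}
The thermodynamic Bethe ansatz starts from (\ref{eq:BT}).

Taken root by root the hypothesis is false \cite{DL,BVV,EKS}. What
thermodynamics needs is that it hold for all but $o(L)$ roots when $M$ is
proportional to $L$. This is the question treated here.

\subsection{Present work}

Let $\gamma/\pi$ be irrational. We prove the following.

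(A) Take {\em any} sequence of eigenstates with $L\to\infty$, and any vague
limit $\mu$ of $L^{-1}\sum_j\delta_{w_j}$. Then $\mu$ is a sum of admissible
strings, with center densities $\rho_{n,v}$, and of a measure invariant under
all imaginary translations ({\sc Theorem} \ref{th:measure}). The densities
satisfy (\ref{eq:BT}) ({\sc Theorem} \ref{th:BT}). Along a subsequence they
are realized, up to an arbitrarily small density, by actual strings with
deviations $e^{-cL}$ ({\sc Theorem} \ref{th:micro}). There is no condition on
the energy or the magnetization.

(B) For every $\varepsilon>0$ there are $N,c>0$ such that, for large $L$, in
all but a proportion $e^{-cL}$ of the $2^L$ eigenstates all but
$\varepsilon L$ roots form admissible strings of length at most $N$ with
deviations less than $e^{-cL}$ ({\sc Theorem} \ref{th:typical}).

(C) Statement (B) holds for the XXX chain. So does (A), without the invariant
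part, if $\limsup M/L<\frac12$ ({\sc Theorem} \ref{th:XXX}).

The proof starts from the fact that (\ref{eq:TS}) makes the Lax operator with
$n$-dimensional auxiliary space unitary on a line. This bounds certain cross
ratios of transfer matrix eigenvalues on whole strips, uniformly in $L$. As
$L\to\infty$ the cross ratios define a tree over each orbit $u+i\gamma\Z$.
The bounds fix the shape of the tree, Poincar\'e recurrence locates its root,
and the strings can then be read off.

Section \ref{sec:be} contains the bounds and Section \ref{sec:limit} the
analysis of the tree. Sections \ref{sec:strings}, \ref{sec:typical} and
\ref{sec:XXX} prove (A), (B) and (C). Section \ref{sec:discussion} lists what
is left open. The potential theory that we need is in Appendix \ref{app}.

Let us comment on earlier work. Kuniba and Nakanishi \cite{KN} proved that,
for fixed $L$ and near $q=0$, generic string solutions correspond to generic
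solutions of a linear congruence. They set the critical regime aside. Our
starting point is their method of comparing orders in $q$ in the Bethe
equation, with exponential rates in $L$ in place of those orders. Kirillov
and Liskova \cite{KL} counted states in the critical regime under the
hypothesis. Kozlowski \cite{Ko} proved the condensation of real roots for
ground states and their particle-hole excitations. In \cite{GGKS} the free
energy at high temperature is derived rigorously by a method that avoids
strings. The asymptotic unitarity of fused transfer matrices was exploited in
\cite{IMP}. The correspondence between admissible strings and unitary
representations goes back to \cite{KR}, and it underlies the string-charge
duality of \cite{IQNB}, where the hypothesis is assumed. Our cross ratios are
the usual $Y$-functions (cf.\ \cite{KSS}), and the passage from cross ratios
to trees is a familiar one (cf.\ \cite{MS}).

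\section{Bethe equation at $|q|=1$}\label{sec:be}

Up to the end of Section \ref{sec:typical}, $\gamma/\pi$ is irrational.
We write $u=x+iy$.

\subsection{Bethe roots}

Let $S=\operatorname{diag}(\frac{n+1}2-k)_{k=1}^n$. Let $S^-$ be the
$n\times n$ matrix whose only nonzero entries are $d_k$ at $(k+1,k)$, where
$d_k^2=\sin(k\gamma)\sin((n-k)\gamma)$, and let $S^+$ be its transpose. Put
\begin{equation*}
\mathcal L_n(u)=\begin{pmatrix}\sinh(u+i\gamma S)&iS^-\\
iS^+&\sinh(u-i\gamma S)\end{pmatrix}\in\operatorname{End}(\C^n\otimes\C^2).
\end{equation*}
The transfer matrix $T_n(u)$ is the trace over $\C^n$ of the product of
$\mathcal L_n(u)$ over the $L$ sites. Thus $T_0=0$ and
$T_1=\phi:=\sinh^Lu$. The $T_n(u)$ commute with each other and with $H$, and
they satisfy the fusion relation \cite{KR}
\begin{equation}\label{eq:fusion}
\begin{split}
T_n(u)T_2(u+\tfrac{in\gamma}2)
={}&\phi(u+\tfrac{i(n-1)\gamma}2)\,T_{n+1}(u+\tfrac{i\gamma}2)\\
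&+\phi(u+\tfrac{i(n+1)\gamma}2)\,T_{n-1}(u-\tfrac{i\gamma}2).
\end{split}
\end{equation}
Conjugating the auxiliary space by $\sigma^y$ shows that
$T_2(u)^\dagger=T_2(\bar u)$. So there is a basis of joint eigenvectors of
the $T_n(u)$ and of $\sum_k\sigma_k^z$. By an {\em eigenstate} we mean a
member of such a basis, and $T_n(u)$ will also denote its eigenvalue. Spin
reversal commutes with $T_2(u)$, so we may assume $M\le L/2$.

\begin{lemma}\label{lem:Q}
For each eigenstate there is a unique $Q(u)=\sum_{k=0}^Mc_ke^{(M-2k)u}$ with
$c_0=1$ such that
\begin{equation}\label{eq:TQ}
T_2(u)Q(u)=\phi(u+\tfrac{i\gamma}2)Q(u-i\gamma)
+\phi(u-\tfrac{i\gamma}2)Q(u+i\gamma).
\end{equation}
The $c_k$ are real and $c_M\neq0$.
\end{lemma}
\begin{proof}
For generic anisotropy, twist and inhomogeneities the Bethe vectors form a
basis \cite{TV}. Each eigenvalue then satisfies the deformation of
(\ref{eq:TQ}) with some $Q\ne0$ in the span of the $e^{(M-2k)u}$. Our joint
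eigenvalue is a limit of deformed ones. Normalizing $Q$ and passing to the
limit, we get a nonzero solution of (\ref{eq:TQ}).

As $x\to\pm\infty$ we have $T_2/\phi\to2\cos\gamma(L/2-M)$. If $Q$ behaves
like $e^{\pm du}$ there, (\ref{eq:TQ}) gives the limit $2\cos\gamma(L/2-d)$.
Since $d\le M\le L/2$, irrationality forces $d=M$. Hence $c_0c_M\ne0$ for
every nonzero solution, which also gives uniqueness. Since $T_2$ is real on
$\R$, so is $Q$.
\end{proof}

The {\em Bethe roots} of the eigenstate are the $M$ zeros of $Q$ in
$\C/i\pi\Z$. This definition includes singular solutions.

We call integers $j,k,l,\dots$ {\em links} and half-odd integers
$\alpha,\beta,\dots$ {\em points}, and write $j^\pm=j\pm\frac12$. Put
$u_r=u+ir\gamma$ and, suppressing $u$,
\begin{gather*}
Q_\alpha=Q(u_\alpha),\qquad \phi_j=\phi(u_j),\qquad
h_j=\frac{\phi_j}{Q_{j^-}Q_{j^+}},\\
T_{\alpha,\beta}=T_{\beta-\alpha}(u_{(\alpha+\beta)/2})\qquad
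\alpha\le\beta.
\end{gather*}
Induction with (\ref{eq:fusion}) and (\ref{eq:TQ}) gives
\begin{equation}\label{eq:sum}
T_{\alpha,\beta}=Q_\alpha Q_\beta\sum_{\alpha<j<\beta}h_j .
\end{equation}
It follows that
\begin{equation}\label{eq:three}
T_{\alpha,\kappa}Q_\beta=T_{\alpha,\beta}Q_\kappa+T_{\beta,\kappa}Q_\alpha
\qquad\alpha\le\beta\le\kappa,
\end{equation}
and that for $k<l$
\begin{equation}\label{eq:Y}
Y_{k,l}:=\frac{T_{k^-,l^+}T_{k^+,l^-}}{\phi_k\phi_l}
=\frac{T_{k^-,l^-}T_{k^+,l^+}}{\phi_k\phi_l}-1 .
\end{equation}

Let $\ell$ be a horizontal line on which $2y+m\gamma\in\pi\Z$ for some
$m\in\Z$. Put $F^*(u)=\overline{F(u^*)}$, where $u^*$ is the reflection of
$u$ in $\ell$. Reality and periodicity give the {\em mirror symmetry}
\begin{equation}\label{eq:mirror}
Q_\alpha^*=\pm Q_{m-\alpha},\qquad
T_{\alpha,\beta}^*=\pm T_{m-\beta,m-\alpha},
\end{equation}
with signs independent of $\alpha$ and $\beta$.

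\subsection{Arches}

The {\em height} of the link $j$ at $u$ is
$\eta_j=\dist(y+j\gamma,\pi\Z)\in[0,\frac\pi2]$. We have
\begin{equation}\label{eq:height}
\sin^2\eta_k-\sin^2\eta_j=\sin((k-j)\gamma)\sin(2y+(k+j)\gamma).
\end{equation}
So distinct links $j,k$ have equal height only if $2y+(j+k)\gamma\in\pi\Z$.
In that case $j+k$ is determined by $y$, and the reflection $r\mapsto j+k-r$
preserves all heights. In particular no three links have equal height. For
almost every $u$ all heights are distinct.

\begin{definition}
A pair of links $k<l$ is an {\em arch} at $u$, of length $l-k$, if
$\eta_j<\min(\eta_k,\eta_l)$ for all $k<j<l$. It is {\em symmetric} if
$\eta_k=\eta_l$. If it has a unique highest interior link $m$, the arches
$(k,m)$ and $(m,l)$ are its {\em children}.
\end{definition}

The heights are dense in $[0,\frac\pi2]$ as $j\to\pm\infty$. Hence, when they
are distinct, every finite set of links lies inside an arch. An arch properly
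contained in another one is then contained in one of its children.

Let $\Sigma_n$ be the set of $u\in\C/i\pi\Z$ at which $(0,n)$ is an arch. The
{\em center line} of type $(n,v)$ is
$\ell_{n,v}=\{y+n\gamma/2=\pi(1-v)/4\}$. For $u\in\ell_{n,v}$ the $u_\alpha$
with $0<\alpha<n$ form the string (\ref{eq:string}).

\begin{lemma}\label{lem:arch}
(i) $(0,n)$ is a symmetric arch at $u$ if and only if $u\in\ell_{n,v}$ with
$(n,v)$ admissible.

(ii) Let $n\ge2$ and $\Sigma_n\neq\emptyset$. Then $(n,v)$ is admissible for
exactly one $v$, and $\Sigma_n$ is an open strip symmetric about
$\ell_{n,v}$. On its closure $\eta_0,\eta_n>0$.

(iii) On each open half of this strip the highest interior link is unique and
constant. On $\ell_{n,v}$, if $n\ge3$, there are two highest interior links
$p<p'=n-p$. The largest interior height attains its minimum over the closed
strip on $\ell_{n,v}$. We denote this minimum by $\underline\eta(n)$.
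\end{lemma}
\begin{proof}
(i) follows from (\ref{eq:height}). By the same formula, each inequality
defining $\Sigma_n$ confines $2y$ mod $2\pi$ to an open half circle. Their
intersection is an arc invariant under $y\mapsto-y-n\gamma$, so it contains
exactly one fixed point. At most one link has height $0$. This proves (ii).

If two interior links share the largest interior height, the reflection
exchanging them also exchanges $0$ and $n$, so $u\in\ell_{n,v}$. On that line
a middle link has height $0$, and it is the highest only if $n=2$. When $u$
leaves the line, one of $\eta_p,\eta_{p'}$ increases. It keeps increasing in
$\Sigma_n$ because it cannot reach $\pi/2$ there. This proves (iii).
\end{proof}

\subsection{Unitarity bound}

Fix an admissible $(n,v)$, and put $z=u+in\gamma/2$ and
\begin{equation*}
R=\frac{\mathcal L_n(z+i\gamma/2)}{\sinh u_n},\qquad
t=\frac{T_{0^+,n^+}}{\phi_n}.
\end{equation*}
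Thus $t$ is the transfer matrix built from $R$. With reflection in
$\ell_{n,v}$ we have $t^*=T_{0^-,n^-}/\phi_0$ and $tt^*=1+Y_{0,n}$.

\begin{lemma}\label{lem:unitary}
We have $\det R=(\sinh u_0/\sinh u_n)^{n-1}$. On $\ell_{n,v}$ the matrix $R$
is unitary, and $|1+Y_{0,n}|\le n^2$.
\end{lemma}
\begin{proof}
$\mathcal L_n(z+i\gamma/2)$ is the direct sum of two $1\times1$ blocks
$\sinh u_n$ and of the blocks
\begin{equation*}
\begin{pmatrix}\sinh(z+i\theta_k)&id_k\\ id_k&\sinh(z-i\theta_k)\end{pmatrix},
\qquad\theta_k=(\tfrac n2-k)\gamma,\quad 1\le k<n.
\end{equation*}
Each of these has determinant $\sinh u_0\sinh u_n$, of modulus
$|\sinh u_n|^2$ on $\ell_{n,v}$. For $v=1$ it has there the form
$\left(\begin{smallmatrix}A&id\\ id&\bar A\end{smallmatrix}\right)$ with $d$
real, by (\ref{eq:TS}). For $v=-1$ it is $i$ times such a matrix. So $R$ is
unitary, and $|t|\le n$.
\end{proof}

\begin{proposition}\label{pr:bound}
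There are constants $C_n$, independent of $L$ and of the eigenstate, such
that $|Y_{0,n}|\le C_n$ on $\Sigma_n$.
\end{proposition}
\begin{proof}
We use induction on $n$, starting from $Y_{0,1}=0$. For $n\ge2$ the function
$Y_{0,n}$ is holomorphic and bounded on the closed strip. By the
Phragm\'en--Lindel\"of principle it suffices to bound it on the boundary. By
mirror symmetry we may take the boundary line on which
$\eta_0=\eta_m<\eta_n$ for some $0<m<n$. Put $k=m-n$. On this line $(0,m)$
and $(k,n)$ are symmetric arches, while $(k,0)$ and $(m,n)$ are arches of
length less than $n$. So $Y_{0,m}$, $Y_{k,n}$, $Y_{k,0}$ and $Y_{m,n}$ are
uniformly bounded. Moreover $Y_{k,m}=\overline{Y_{0,n}}$ by
(\ref{eq:mirror}).

Choose $f_\alpha$ with $f_{j^+}-f_{j^-}=h_j$. By (\ref{eq:sum}) and
(\ref{eq:Y}),
\begin{equation*}
1+2Y_{j,l}=\frac{2f_{j^-}f_{j^+}+2f_{l^-}f_{l^+}
-(f_{j^-}+f_{j^+})(f_{l^-}+f_{l^+})}{h_jh_l}.
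\end{equation*}
The right side is symmetric in $j,l$, equals $-1$ for $j=l$, and defines a
matrix of rank at most $3$. So its minor on $\{k,0,m,n\}$ vanishes. With
$X=1+2Y_{0,n}$ this minor is $|X|^4+O(1+|X|^3)$. Hence $X$ is bounded.
\end{proof}

\section{Thermodynamic limit}\label{sec:limit}

\subsection{Potentials}

Fix a sequence of eigenstates with $L\to\infty$. For a sequence of functions
$F$ we write
\begin{equation*}
\pot F=\lim_{L\to\infty}L^{-1}\log|F|
\end{equation*}
and call it the {\em potential} of $F$. See Appendix \ref{app:facts}. We pass
to subsequences freely, so that the countably many potentials below exist.

Rescale $Q$ by a positive constant so that
$|Q(u)|=\prod_j2e^{-|\re w_j|}|\sinh(u-w_j)|$. We may assume that
$L^{-1}\sum_j\delta_{w_j}$ converges on the cylinder compactified by
$x=\pm\infty$. Let $\mu$ be the restriction of the limit to the cylinder.
Its mass satisfies $|\mu|\le\frac12$, and
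\begin{equation*}
\pot Q(u)=\int\bigl(\log|2\sinh(u-w)|-|\re w|\bigr)d\mu(w)+\text{const}\cdot x.
\end{equation*}
The Riesz measure of $\pot{Q_\alpha}$ is
$\mu_\alpha=\mu(\,\cdot+i\alpha\gamma)$. Put
\begin{equation*}
V=\pot{h_0},\qquad V_j=\pot{h_j}=V(u_j),\qquad \nu=\mu_{0^-}+\mu_{0^+}.
\end{equation*}
The value $V_j$ depends only on $x$ and $\eta_j$. Our aim is to show that the
$V_j$ are ordered along each arch as the heights are. We begin with the
average over $x$.

Let $\Omega$ be the $\pi$-periodic function equal to $y(\pi-y)$ on $[0,\pi]$.
It is the integral over $x$ of $\log|\sinh(x+iy)/\sinh x|$. Hence
\begin{equation}\label{eq:W}
\begin{split}
W(y)&:=\int\bigl(V(x+iy)-V(x)\bigr)dx\\
&=\Omega(y)-\int\bigl(\Omega(y-\im w)-\Omega(\im w)\bigr)d\nu(w),
\end{split}
\end{equation}
and the integrals converge absolutely.

\begin{lemma}\label{lem:W}
(i) There is $y_0\in(0,\frac\pi2]$ such that $W$ is strictly increasing on
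$[0,y_0]$ and constant on $[y_0,\frac\pi2]$.

(ii) If $y_0<\frac\pi2$, then $|\mu|=\frac12$ and $\nu$ vanishes on
$\{\eta_0>y_0\}$.

(iii) If $V(x+ia)=V(x+ib)$ for almost all $x$, where
$y_0\le a<b\le\frac\pi2$, then $V$ is independent of $y$ on $\{\eta_0>y_0\}$.
\end{lemma}
\begin{proof}
Let $\bar\nu$ be the projection of $\nu$ to the circle $\R/\pi\Z$. Then
\begin{equation*}
W''=2\pi(\delta_0-\bar\nu)-2(1-2|\mu|).
\end{equation*}
So $W$ is concave on $[0,\pi]$, and it is symmetric about $\frac\pi2$. It is
not constant, since $\bar\nu$ is the sum of a measure and its translate by
$\gamma$ and cannot equal $\delta_0$. This gives (i) and (ii).

On $y_0<y<\pi-y_0$ the function $\partial_yV$ is harmonic, odd about
$\frac\pi2$, and bounded in $L^1(dx)$. Its Fourier transform in $x$ is
therefore $C(\xi)\sinh\xi(y-\frac\pi2)$ for $\xi\ne0$. In (iii) the integral
of this over $a<y<b$ vanishes, so $C=0$.
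\end{proof}

No $\pot{T_n}$ with $n\ge1$ is identically $-\infty$. Otherwise
(\ref{eq:sum}) would give $\pot{h_n-h_0}\equiv-\infty$ and $V_n=V_0$. Then
$W$ would have the periods $\pi$ and $n\gamma$, and would be constant.

\subsection{The tree}

For $\alpha<\beta$ put
$D_{\alpha\beta}=D_{\beta\alpha}=\pot{T_{\alpha,\beta}/Q_\alpha Q_\beta}$.
Then $D_{j^-j^+}=V_j$, and (\ref{eq:sum}) gives
\begin{equation}\label{eq:ultra}
D_{\alpha\kappa}\le\max(D_{\alpha\beta},D_{\beta\kappa})
\end{equation}
for distinct $\alpha,\beta,\kappa$. By (P2) of Appendix \ref{app:facts} this
holds at every $u$ where all the potentials involved are finite. In
particular it holds almost everywhere on each horizontal line.

Fix such a $u$. Take a copy of $\R$ for each point $\alpha$, and glue the
copies $\alpha$ and $\beta$ along $[D_{\alpha\beta},\infty)$. The result is a
metric tree. We call the real coordinate on it the {\em level}. Each $\alpha$
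is an end of the tree, and $D_{\alpha\beta}$ is the top level on the geodesic
$[\alpha\beta]$. The {\em branches} at an element $o$ are the components of
its complement. Exactly one of them is upward. For any $o$ there are numbers
$\omega_\alpha$ such that
\begin{equation}\label{eq:gromov}
D_{\alpha\beta}=\omega_\alpha+\omega_\beta-\dist(o,[\alpha\beta]).
\end{equation}
Indeed, take the top level on the ray from $o$ to $\alpha$, minus half the
level of $o$. Consequently, for four distinct ends,
\begin{equation}\label{eq:dist}
\dist([\alpha\beta],[\kappa\delta])
=\max(0,\,D_{\alpha\kappa}+D_{\beta\delta}-D_{\alpha\beta}-D_{\kappa\delta}).
\end{equation}
By (P2), a weak inequality or an identity among such quantities that holds
almost everywhere on one side of a horizontal line also holds almost
everywhere on the line.

Let $g_j$ be the geodesic oriented from $j^-$ to $j^+$. For an arch $(k,l)$
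of length at least $2$ put
\begin{equation*}
\lambda_{k,l}=-\pot{Y_{k,l}}=V_k+V_l-D_{k^+l^-}-D_{k^-l^+},
\end{equation*}
and put $\lambda_{k,k+1}=\infty$. By {\sc Proposition} \ref{pr:bound},
$\lambda_{0,n}$ is a non-negative superharmonic function on $\Sigma_n$. So it
is either identically zero or everywhere positive.

Suppose $\lambda_{k,l}>0$. By (\ref{eq:dist}), $g_k$ and $g_l$ share a segment
of length $\lambda_{k,l}$, which they traverse in opposite directions. Its
{\em outer end} lies on $[k^-l^+]$ and its {\em inner end} on $[k^+l^-]$. For
$l=k+1$ the segment is a ray.

\begin{lemma}\label{lem:triangle}
Suppose that $\lambda$ is positive for an arch $(k,l)$ and for its children
$(k,m)$, $(m,l)$. Then $g_k,g_m,g_l$ pass through one element $o$, and their
ends lie in three branches at $o$, grouped in one of two ways:
\begin{align*}
\mathrm{(I)}\quad&\{k^+,m^-\},\ \{m^+,l^-\},\ \{l^+,k^-\};\\
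\mathrm{(II)}\quad&\{k^-,m^+\},\ \{m^-,l^+\},\ \{l^-,k^+\}.
\end{align*}
If a child has length $1$, the type is {\rm(I)}.
\end{lemma}
\begin{proof}
Three pairwise intersecting subtrees have a common element $o$. Each pair of
our geodesics shares a branch at $o$, which is incoming for one and outgoing
for the other. No branch is incoming for two of them, or outgoing for two of
them. So the three geodesics are joined cyclically, in one of the two cyclic
orders. If $k^+=m^-$ or $m^+=l^-$, only (I) is possible.
\end{proof}

\subsection{Shape of the tree}

\begin{definition}
The length $1$ is {\em sound}. An admissible length $n\ge2$ is {\em sound} if
$\lambda_{0,n}>0$ and, at almost every $u\in\Sigma_n$, the children of
$(0,n)$ have sound lengths and the type is (I).
\end{definition}

The length $2$ is sound. Indeed $Y_{0,2}$ contains the factor $\phi_1$, so
$\lambda_{0,2}=\infty$ at $u_1=0$.

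\begin{lemma}\label{lem:step}
Let $(n,v)$ be admissible with $n\ge3$, and let $p,p'$ be as in {\sc Lemma}
\ref{lem:arch}. Suppose that the lengths $p$, $p'-p$ and $n-p$ are sound.
Then either $n$ is sound, or $V_n\le V_p$ almost everywhere on $\ell_{n,v}$.
\end{lemma}
\begin{proof}
Near $\ell_{n,v}$ the pairs $(0,p)$, $(p,p')$, $(p',n)$ are arches. Let
$\Sigma^+$ be the half of $\Sigma_n$ on which $p$ is the highest interior
link. There $(0,n)$ has the children $(0,p)$ and $(p,n)$. Near the line,
$(p,n)$ has the children $(p,p')$ and $(p',n)$, and it is of type (I). If
$p>1$, this gives
\begin{equation}\label{eq:side}
\dist([p'^+n^-],g_p)=\lambda_{p',n}>0.
\end{equation}
The identity passes to $\ell_{n,v}$.

Work at a point of $\ell_{n,v}$, outside a null set. Let $o$ be the element at
which $p^-$, $p^+$, $p'^+$ lie in three different branches $E_1,E_2,E_3$.
Since $\lambda_{p,p'}>0$ we have $p'^-\in E_2$. We have $n^-\in E_3$, by
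(\ref{eq:side}) or because $n^-=p'^+$. By (\ref{eq:mirror}) the map
$\alpha\mapsto n-\alpha$ induces a level preserving automorphism of the tree.
It fixes $o$ and exchanges $E_1$ and $E_3$. Hence $0^+\in E_1$, the geodesic
$[0^+n^-]$ passes through $o$, and neither $E_1$ nor $E_3$ is upward.

Suppose $\lambda_{0,n}\equiv0$. If $n^+$ were in the upward branch at $o$,
then so would be its mirror image $0^-$. The geodesics $[0^-n^+]$ and
$[0^+n^-]$ would be disjoint, contrary to $\lambda_{0,n}=0$. So neither end
of $g_n$ is in the upward branch, and $V_n$ is at most the level of $o$.
As $o\in g_p$, we get $V_n\le V_p$.

Suppose $\lambda_{0,n}>0$. We must show that $(0,n)$ is of type (I) on
$\Sigma^+$; the other half follows by mirror symmetry. We may assume $p>1$.
The function
\begin{equation*}
\chi=\Bigl\langle\frac{T_{0^+,p^-}T_{p^+,n^-}T_{0^-,n^+}}
{\phi_0\phi_p\phi_n}\Bigr\rangle
=D_{0^+p^-}+D_{p^+n^-}+D_{0^-n^+}-V_0-V_p-V_n
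\end{equation*}
is subharmonic on $\Sigma^+$. By (\ref{eq:gromov}) it is negative for type
(I) and zero for type (II). By the maximum principle one type prevails almost
everywhere. Type (II) would give $\dist([0^+n^-],g_p)=\lambda_{0,n}$ on
$\Sigma^+$, and hence on $\ell_{n,v}$. This is impossible, because there both
geodesics contain $o$.
\end{proof}

\begin{proposition}\label{pr:cases}
One of the following holds.
\begin{itemize}
\item[(a)] Every admissible length is sound.
\item[(b)] $y_0<\frac\pi2$, the function $V$ is independent of $y$ on
$\{\eta_0>y_0\}$, and every admissible $n$ with $\underline\eta(n)<y_0$ is
sound.
\end{itemize}
\end{proposition}
\begin{proof}
The second alternative of {\sc Lemma} \ref{lem:step} gives
$W(\eta_n)\le W(\eta_p)$, where $\eta_p=\underline\eta(n)<\eta_n$. By
{\sc Lemma} \ref{lem:W}(i) it implies $\underline\eta(n)\ge y_0$ and
$V_n=V_p$ almost everywhere on $\ell_{n,v}$. If (a) fails, apply this to the
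least admissible length that is not sound. {\sc Lemma} \ref{lem:W}(iii) then
gives the first two assertions of (b).

By {\sc Lemma} \ref{lem:arch}(iii), those of the lengths $p$, $p'-p$, $n-p$
that exceed $1$ have $\underline\eta\le\underline\eta(n)$. So the last
assertion follows by induction on $n$.
\end{proof}

Put $y_*=\frac\pi2$ in case (a), and $y_*=y_0$ otherwise. Every arch whose
interior heights are less than $y_*$ has sound length.

\subsection{Root of the tree}

An arch $(k,l)$ of sound length is called {\em regular} if the level
decreases as one enters $g_k\cap g_l$ from its outer end. Otherwise it is
{\em irregular}. Looking at the three branches at the outer end, we find
\begin{equation}\label{eq:regular}
\begin{aligned}
&D_{k^-l^+}=\max(V_k,V_l),&&D_{k^-l^-}=V_k&&\text{if regular},\\
&D_{k^-l^+}<\min(V_k,V_l),&&D_{k^-l^-}=V_l&&\text{if irregular}.
\end{aligned}
\end{equation}

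\begin{lemma}\label{lem:children}
Let $(k,l)$ be an arch of type {\rm(I)} with children $(k,m)$, $(m,l)$.

(i) If one child is irregular, then the other is regular, $V_k\neq V_l$, and
$(k,l)$ is irregular with $D_{k^-l^+}=\min(V_k,V_l)-\lambda_{k,l}$.

(ii) If both children are regular, then $V_m\le\min(V_k,V_l)$. If $(k,l)$ is
regular as well, then $V_m\le\min(V_k,V_l)-\lambda_{k,l}$.
\end{lemma}
\begin{proof}
The element $o$ of {\sc Lemma} \ref{lem:triangle} is the inner end for $(k,l)$
and the outer end for both children. The child $(k,m)$ is irregular exactly
when the branch containing $k^+,m^-$ is upward. Then the other two branches
descend, and $V_l$ equals the level of $o$, which is less than $V_k$. This
gives (i). In (ii) the level of $o$ is $V_m$, and $o\in g_k\cap g_l$.
\end{proof}

\begin{theorem}\label{th:order}
For almost every $u$ the following holds for each arch $(k,l)$ whose interior
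heights are less than $y_*$.

(i) $V_j\le\min(V_k,V_l)$ for $k<j<l$, and $D_{k^-\alpha}=V_k$ for
$k<\alpha<l$.

(ii) If $\min(\eta_k,\eta_l)<y_*$, then $(k,l)$ is regular, and
$V_j\le\min(V_k,V_l)-\lambda_{k,l}$ for $k<j<l$.
\end{theorem}
\begin{proof}
We first prove the regularity in (ii). In case (a), suppose that $(0,n)$ is
an irregular arch on a set of positive area. Apply the Poincar\'e recurrence
theorem to $u\mapsto u+in\gamma$. At almost every $u$ of that set, some
$(jn,(j+1)n)$ with $j\ge1$ is a second irregular arch. The shortest arch
containing both has one of them in each child. By {\sc Lemma}
\ref{lem:children}(i) irregularity passes from a child to its parent. So both
children are irregular, which contradicts the same lemma.

In case (b), let $k'\le k$ and $l'\ge l$ be the nearest links of height
greater than $y_0$. Then $(k',l')$ is an arch of sound length properly
containing $(k,l)$, and $V_{k'}=V_{l'}$. By {\sc Lemma} \ref{lem:children}(i)
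its children, and hence all their descendants, are regular.

The inequalities for $V_j$ now follow from {\sc Lemma} \ref{lem:children}(ii)
by induction on the length, because (ii) applies to every child. For the
last claim of (i) we may assume $l-k\ge2$. Let $m$ be the highest interior
link. If $\alpha<m$, then $V_j<V_k$ for $k<j<\alpha$. If $\alpha>m$, then
$D_{k^-m^+}=\max(V_k,V_m)=V_k$, and $V_j<V_m\le V_k$ for $m<j<\alpha$. In
both cases (\ref{eq:ultra}) gives $D_{k^-\alpha}=V_k$.
\end{proof}

\section{Strings in an arbitrary eigenstate}\label{sec:strings}

\subsection{Distribution of the roots}

\begin{lemma}\label{lem:divide}
Let $r\ge1$. On the set where $\eta_j<\eta_0$ for all $1\le j\le r$, we have
$\mu_{0^+}\le\mu_{r^+}$.
\end{lemma}
\begin{proof}
Let $O$ be the open subset on which these $\eta_j$ are also less than $y_*$.
At almost every $u\in O$, apply {\sc Theorem} \ref{th:order}(i) to $(0,l)$,
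where $l>0$ is the first link higher than $\min(\eta_0,y_*)$. We get
$D_{0^-r^+}=V_0$, that is,
\begin{equation}\label{eq:ratio}
\pot{Q_{r^+}}-\pot{Q_{0^+}}=\pot{T_{0^-,r^+}/\phi_0}.
\end{equation}
The right side is subharmonic on $O$, which proves the claim there. On the
rest of the set $\eta_0>y_*$, and $\mu_{0^+}=0$ by {\sc Lemma}
\ref{lem:W}(ii).
\end{proof}

\begin{theorem}\label{th:measure}
For any sequence of eigenstates with $L\to\infty$, every vague limit $\mu$ of
$L^{-1}\sum_j\delta_{w_j}$ has the form
\begin{equation*}
\mu=\sum_{(n,v)}\sum_{j=1}^n
\rho_{n,v}(dx)\,\delta_{\frac\gamma2(n+1-2j)+\frac\pi4(1-v)}(dy)
+\rho_\infty(dx)\frac{dy}\pi
\end{equation*}
with non-negative measures $\rho_{n,v}$ and $\rho_\infty$ on $\R$.
\end{theorem}
\begin{proof}
Let $f_\alpha$ be the density of $\mu_\alpha$ with respect to
$\sum_\beta2^{-|\beta|}\mu_\beta$. Write
$f_{0^+}=\int_0^\infty\mathbf 1(f_{0^+}>s)\,ds$. Split this integral according
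to the maximal interval of points containing $0^+$ on which $f_\alpha>s$.
The intervals with $n$ points contribute the $n$ translates
$\kappa_n(\,\cdot-ij\gamma)$, $0\le j<n$, of the measure $\kappa_n$ with
density
\begin{equation*}
\Bigl(\min_{0<\alpha<n}f_\alpha-\max(f_{0^-},f_{n^+})\Bigr)_+ .
\end{equation*}
The half-infinite intervals contribute infinitely many translates of two fixed
measures. These vanish because $\mu$ is finite. The whole line contributes
$\inf_\alpha\mu_\alpha$. It is invariant under the irrational rotation, and so
has the form $\rho_\infty(dx)dy/\pi$.

It remains to locate $\kappa_n$. Let $k$ be the last of the links $0,\dots,n$
with the largest height. Where $k<n$, {\sc Lemma} \ref{lem:divide} gives
$f_{k^+}\le f_{n^+}$, so $\kappa_n$ vanishes. By mirror symmetry $\kappa_n$
also vanishes unless the first highest link is $0$. Since no three heights
agree, $\kappa_n$ is carried by the set where $(0,n)$ is a symmetric arch.
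Now use {\sc Lemma} \ref{lem:arch}(i), and let $\rho_{n,v}$ be the restriction
of $\kappa_n$ to $\ell_{n,v}$.
\end{proof}

On a center line $\ell$ the symmetric arches form an infinite nested sequence.
By the theorem, $\mu_\alpha|_\ell$ is the sum of the measures $\rho$ attached
to those that contain $\alpha$. In particular
\begin{equation}\label{eq:rho}
\rho_{n,v}=(\mu_{0^+}-\mu_{0^-})|_{\ell_{n,v}}.
\end{equation}

\subsection{String center equation}

\begin{theorem}\label{th:BT}
The measures $\rho_{n,v}$ are absolutely continuous, and they satisfy
(\ref{eq:BT}) with non-negative functions $\rho^h_{n,v}$.
\end{theorem}
\begin{proof}
Put $\ell=\ell_{n,v}$, and let $\partial_y$ be the mean of the two one-sided
derivatives on $\ell$; see (P3). Inserting {\sc Theorem} \ref{th:measure} in
the definition of $V$ shows that the right side of (\ref{eq:BT}) equals
$\pi^{-1}\partial_yV_n=-\pi^{-1}\partial_yV_0$. The series converges in $L^1$,
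since $\|K_{n,m}^v\|_1\le2m$. If $\eta_0>y_*$ on $\ell$, then
$\partial_yV_n=0$ and $\rho_{n,v}=0$, and we take $\rho^h_{n,v}=0$.

Otherwise {\sc Theorem} \ref{th:order}(ii) applies on both sides of $\ell$, so
$D_{0^-n^+}=\max(V_0,V_n)$ nearby. The lower of the links $0,n$ is an
interior link of the parent of $(0,n)$, and the higher one is an end of it.
By {\sc Theorem} \ref{th:order}(i) the maximum is attained at the higher one.
On $\ell$ the sign of $\partial_y(\eta_n-\eta_0)$ is $\sigma_{n,v}$. So by (P3)
the Riesz measure of $D_{0^-n^+}$ on $\ell$ is
\begin{equation*}
\sigma_{n,v}\pi^{-1}\partial_yV_n-\mu_{0^-}-\mu_{0^+}.
\end{equation*}
It also equals $\rho^h_{n,v}-2\mu_{0^-}$, where we define $\rho^h_{n,v}\ge0$
as the Riesz measure of $\pot{T_{0^-,n^+}}$ on $\ell$. With (\ref{eq:rho})
this is (\ref{eq:BT}). Its right side is an integrable function, so both
measures are absolutely continuous.
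\end{proof}

\subsection{Deviations}

We now pass from densities to individual roots. Let $\ell$ be a horizontal
line. A family of finite multisets $\Xi_L\subset\C$ is {\em tame} if, for some
$c,K>0$ and some compact segment $J\subset\ell$, each $\Xi_L$ with $L$ large
lies within $e^{-cL}$ of $J$ and has at most $K$ elements in any disc of
radius $1/L$. Its {\em size} is $\liminf|\Xi_L|/L$.

For sequences $A,B$ holomorphic near $J$, write $A\approx B$ if
$\pot A=\pot B$ near $J$ and $\pot{A-B}<\pot B$ almost everywhere on $J$.
This relation is transitive and compatible with products. By {\sc Lemma}
\ref{lem:rouche} it transfers tame families of zeros from one side to the
other.

Let $\ell=\ell_{n,v}$, and suppose $\eta_0\le y_*$ on $\ell$. Then
$V_j\le V_0-\lambda_{0,n}$ almost everywhere on $\ell$ for $0<j<n$, by
{\sc Theorem} \ref{th:order}(ii). Hence (\ref{eq:three}), applied to
$0^-,0^+,\alpha$, and (\ref{eq:ratio}) give
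\begin{equation}\label{eq:approx}
Q_\alpha\approx s_\alpha Q_{0^+},\qquad
s_\alpha=T_{0^-,\alpha}/\phi_0\qquad 0<\alpha<n.
\end{equation}

\begin{proposition}\label{pr:tame}
For every admissible $(n,v)$, the function $Q_{0^+}$ has tame families of
zeros along $\ell=\ell_{n,v}$ whose sizes are arbitrarily close to
$\mu_{0^+}(\ell)$.
\end{proposition}
\begin{proof}
Let $\delta$ be $\mu_{0^+}(\ell)$ minus the supremum of these sizes. Let
$(-p,n+p)$ be the next symmetric arch on $\ell$, and let $\delta'$ be the same
quantity for it. We show $\delta\le\delta'$. This suffices, since
$\delta\le\mu_{0^+}(\ell)$ and these masses tend to zero along the nested
sequence of arches. We may assume $\mu_{0^+}(\ell)>0$, so that
$\eta_0\le y_*$. Fix a long segment $J\subset\ell$.

{\em Step 1}. We construct $U_\pm$, $C_\pm$, holomorphic near $J$, such that
\begin{equation}\label{eq:UC}
Q_{0^\pm}\approx U_\pm C_\pm,\qquad Q_{n^\mp}\approx U_\pm^*C_\pm,
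\end{equation}
and such that $\pot{U_\pm}$ has no Riesz mass on $\ell$.

By (P1), $tt^*-1=Y_{0,n}$ is exponentially small, uniformly near $J$. So $t$
has no zeros there. Put $U_+=(t^*)^{-1/2}$ and $C_+=(t^*)^{1/2}Q_{0^+}$.
Since $s_{n^-}=t^*$, (\ref{eq:approx}) gives (\ref{eq:UC}) with the upper
signs.

If $\mu_{0^-}(\ell)=0$, put $U_-=Q_{0^-}/C_-$, where the constant
$C_-\in\{1,i\}$ compensates the sign in (\ref{eq:mirror}). Otherwise the ends
of $(-p,n+p)$ have height at most $y_*$, and the preceding construction gives
$U'_+$, $C'_+$ for that arch. By (\ref{eq:approx}) for that arch,
$Q_{0^-}\approx sQ_{(-p)^+}$ with $s$ holomorphic, and by mirror symmetry
$Q_{n^+}\approx s^*Q_{(n+p)^-}$. The potential $\pot s$ has no mass on $\ell$,
since $\mu_{0^-}=\mu_{(-p)^+}$ there. Put $U_-=sU'_+$ and $C_-=C'_+$. In both
cases $C_-$ has tame families of zeros of size arbitrarily close to
$\mu_{0^-}(\ell)-\delta'$, when $J$ is long.

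{\em Step 2}. By (\ref{eq:three}),
\begin{equation*}
T_{0^-,n^+}Q_{0^+}=\phi_0Q_{n^+}+\phi_nt\,Q_{0^-}.
\end{equation*}
Multiply by $U_+^*$, and use (\ref{eq:UC}), $U_+^*t\approx U_+$ and
$\phi_0=\pm\phi_n^*$. With
\begin{equation*}
G=\phi_nU_+U_-,\qquad A=C_-(G\pm G^*),\qquad B=U_+^*T_{0^-,n^+}Q_{0^+},
\end{equation*}
we obtain $\pot{A-B}<\pot{C_-G}=\pot B$ almost everywhere on $J$. The last
equality holds because $D_{0^-n^+}=V_0$ on $\ell$.

By (\ref{eq:UC}) we have $\pot{G/G^*}=V_n-V_0$. So the proof of {\sc Theorem}
\ref{th:BT} gives $\partial_y\pot G=\pi\sigma_{n,v}(\rho_{n,v}+\rho^h_{n,v})$
on $J$. By {\sc Lemma} \ref{lem:winding}, $G\pm G^*$ has a tame family of
zeros of size close to $\int_J(\rho_{n,v}+\rho^h_{n,v})$. Join it to the
family for $C_-$, and transfer both to $B$ by {\sc Lemma} \ref{lem:rouche}.
The factor $U_+^*$ has no zeros near $J$, and $T_{0^-,n^+}$ accounts for a
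size at most $\int_J\rho^h_{n,v}$. What remains is a tame family of zeros of
$Q_{0^+}$. Up to an arbitrarily small error its size is at least
\begin{equation*}
\mu_{0^-}(\ell)-\delta'+|\rho_{n,v}|=\mu_{0^+}(\ell)-\delta'. \qedhere
\end{equation*}
\end{proof}

\begin{theorem}\label{th:micro}
Every sequence of eigenstates with $L\to\infty$ has a subsequence, with limit
$\mu$, for which the following holds. For all $N$ and $\varepsilon>0$ there
is $c>0$ such that, for large $L$, the Bethe roots contain disjoint strings
with deviations less than $e^{-cL}$, at least $L(|\rho_{n,v}|-\varepsilon)$ of
each admissible type with $n\le N$.
\end{theorem}
\begin{proof}
Center lines that are not related by translations in $i\gamma\Z$ involve roots
near different horizontal lines. So it suffices to treat one center line
$\ell$ and its first symmetric arches
$(k_1,l_1)\subset\dots\subset(k_{r+1},l_{r+1})$. Put
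$m_j=\mu_{k_j^+}(\ell)$. Then $m_j-m_{j+1}$ is the mass $|\rho|$ of the $j$th
type.

Choose a tame family $\Xi_j$ of zeros of $Q_{k_j^+}$, of size greater than
$m_j-\varepsilon$, and empty if $m_j=0$. Apply (\ref{eq:approx}) and
{\sc Lemma} \ref{lem:rouche}. After we discard $\varepsilon L$ elements,
$\Xi_j$ injects into the zeros of each $Q_\alpha$ with $k_j<\alpha<l_j$, with
displacements less than $e^{-cL}$. Consider all the $\Xi_j$ and their images.
Join two elements if their distance is less than $e^{-cL}$, and call the
components clusters. The union is tame, so each cluster is exponentially
small and exponentially close to $\ell$.

For a cluster $X$, let $N_j(X)$ be the minimum over $k_j<\alpha<l_j$ of the
number of zeros of $Q_\alpha$ in $X$. Then $N_j(X)\ge N_{j+1}(X)$. So these
zeros yield disjoint strings, $N_j(X)-N_{j+1}(X)$ of the $j$th type for each
$j\le r$. For large $L$,
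\begin{equation*}
L(m_j-2\varepsilon)\le\sum_XN_j(X)\le L(m_j+\varepsilon).
\end{equation*}
Since $\varepsilon$ is arbitrary, this proves the theorem.
\end{proof}

\section{Completeness of strings for almost all eigenstates}
\label{sec:typical}

{\sc Theorem} \ref{th:measure} leaves room for $\rho_\infty$ and for roots
escaping to infinity. We show that both are absent in almost all eigenstates.

\subsection{Typical sequences}

Fix an admissible $(n,v)$ with $n\ge2$. Let $R_{ab}$ be the four $n\times n$
blocks of $R$. Let $r(u)$ be the spectral radius of the map
$\mathcal E(X)=\frac12\sum_{a,b}R_{ab}XR_{ab}^\dagger$. The mean of $|t(u)|^2$
over the $2^L$ eigenstates is at most
\begin{equation}\label{eq:mean}
2^{-L}\tr\bigl(t(u)^\dagger t(u)\bigr)=\tr\mathcal E^L\le n^2r(u)^L.
\end{equation}
Fix a countable dense subset of each $\Sigma_n$. A sequence of eigenstates is
{\em typical} if $\limsup L^{-1}\log|t(u)|\le\frac12\log r(u)$ for every $n$
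and every $u$ in that subset.

\begin{lemma}\label{lem:typical}
If the sequence is typical and $\lambda_{0,n}>0$, then on $\Sigma_n$
\begin{equation}\label{eq:typical}
\pot{t^*}=-\pot t=\frac{n-1}{2n}\pot{\phi_n/\phi_0}.
\end{equation}
\end{lemma}
\begin{proof}
Since $tt^*\to1$ locally uniformly, $L^{-1}\log|t|$ converges locally
uniformly to a harmonic function that vanishes on $\ell_{n,v}$. By continuity
$\pot t\le\frac12\log r$ on $\Sigma_n$.

Let $u\in\ell_{n,v}$ with $x\ne0$. Since $R$ is unitary, $\mathcal E$
preserves the identity and the trace, and does not increase the
Hilbert--Schmidt norm. If $\mathcal E(X)=\omega X$ with $X\ne0$ and
$|\omega|=1$, equality of the norms forces
$R(X\otimes1)R^\dagger=\omega X\otimes1$. That is, $R_{ab}X=\omega XR_{ab}$.
The blocks $R_{11},R_{22}$ are diagonal and invertible, and
$R_{11}R_{22}^{-1}$ has distinct entries. So $X$ is diagonal and $\omega=1$.
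Then $X$ commutes with $S^-$ and is scalar.

Hence $1$ is a simple eigenvalue of $\mathcal E$, and the others are smaller
in modulus. Therefore $r(u)=1$, and first order perturbation gives
\begin{equation*}
\partial_y\log r=\frac1{2n}\partial_y\tr RR^\dagger
=\frac1n\partial_y\log|\det R|.
\end{equation*}
The functions $\pot t\le\frac12\log r$ touch at $u$, so their derivatives
agree. By {\sc Lemma} \ref{lem:unitary}, the harmonic functions in
(\ref{eq:typical}) have the same Cauchy data on $\ell_{n,v}$.
\end{proof}

\begin{proposition}\label{pr:sumrule}
For a typical sequence, $\sum_{(m,v')}m|\rho_{m,v'}|=\frac12$.
\end{proposition}
\begin{proof}
In case (b) of {\sc Proposition} \ref{pr:cases}, {\sc Lemma} \ref{lem:W}(ii)
gives $|\mu|=\frac12$ and $\rho_\infty=0$. So assume (a). For every
admissible $n\ge2$ we have $\pot{t^*}=\pot{Q_{n^-}/Q_{0^+}}$ by
(\ref{eq:ratio}).

On $\ell_{n,v}$ write $\im u_n\equiv\sigma(\frac\pi2-\zeta)$ mod $\pi$, with
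$\sigma=\pm1$ and $0<\zeta<\frac\pi2$. For each type $(m,v')$, let
$\vartheta_j\in(-\frac\pi2,\frac\pi2)$ represent $\im u_j$ on $\ell_{m,v'}$,
where $0\le j\le m$. Then $\vartheta_{m-j}=-\vartheta_j$. Apply $\partial_y$
to (\ref{eq:typical}) on $\ell_{n,v}$ and integrate over $x$. With the
convention $\Omega'(0)=0$ we get
\begin{equation}\label{eq:flux}
\Bigl(1-\frac1n\Bigr)\zeta=\sum_{(m,v')}|\rho_{m,v'}|
\sum_{j=1}^m\Omega'\Bigl(\frac\pi2-\zeta-\sigma\vartheta_j\Bigr).
\end{equation}
The measure $\rho_\infty$ does not contribute, since $\Omega'$ has mean zero.

Each term $\Omega'$ is at most $2\zeta+2\sigma\vartheta_j$, with equality for
small $\zeta$. Put $\Lambda=\sum_{(m,v')}|\rho_{m,v'}|\vartheta_m$. There are
infinitely many admissible $n$, and $\zeta\to0$ as $n\to\infty$ because the
heights are dense. Dominated convergence in (\ref{eq:flux}) gives $\Lambda=0$.
Therefore (\ref{eq:flux}) implies
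$1-\frac1n\le2\sum m|\rho_{m,v'}|$. Let $n\to\infty$, and recall that
$|\mu|\le\frac12$.
\end{proof}

\subsection{The string hypothesis}

\begin{theorem}\label{th:typical}
For every $\varepsilon>0$ there are $N,c>0$ such that the following holds for
all large $L$. In all but at most $e^{-cL}2^L$ eigenstates, all but at most
$\varepsilon L$ of the Bethe roots can be partitioned into admissible strings
of length at most $N$ with deviations less than $e^{-cL}$.
\end{theorem}
\begin{proof}
Suppose not. Then for each $j$ there is an arbitrarily large $L$ for which the
property with $N=j$, $c=1/j$ fails in a proportion greater than $e^{-L/j}$ of
the eigenstates. Enumerate the pairs $(n,u)$ in the definition of typical
sequences. By (\ref{eq:mean}), the bounds $|t(u)|^2\le e^{2L/j}n^2r(u)^L$ for
the first $j$ pairs exclude a proportion at most $je^{-2L/j}$. So for large
$L$ some failing eigenstate satisfies all of them. These eigenstates form a
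typical sequence. {\sc Theorem} \ref{th:micro} and {\sc Proposition}
\ref{pr:sumrule} now give a contradiction, since $M\le L/2$.
\end{proof}

\section{The XXX chain}\label{sec:XXX}

For the XXX chain replace $\sinh u$ by $u$, $\gamma$ by $1$, $d_k^2$ by
$k(n-k)$, and the cylinder by $\C$. Each eigenvalue of $T_2$ occurs on a
highest weight vector, of spin $L/2-M$. Then (\ref{eq:TQ}) has a unique monic
polynomial solution $Q$ of degree $M$ \cite{MTV}, and $Q$ is real. Its zeros
are the Bethe roots. Only $v=1$ occurs, every length is admissible, and in
(\ref{eq:BT}) we have $\sigma_n=1$ and $a_n(x)=\frac n{2\pi}(x^2+n^2/4)^{-1}$.

\begin{theorem}\label{th:XXX}
For the XXX chain the following holds.

(i) {\sc Theorems} \ref{th:measure}, \ref{th:BT} and \ref{th:micro} hold, with
$\rho_\infty=0$, for every sequence of eigenstates with
$\limsup M/L<\frac12$.

(ii) {\sc Theorem} \ref{th:typical} holds as stated.
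\end{theorem}
\begin{proof}
The heights are now $\eta_j=|y+j|$. For $n\ge2$ we have
$\Sigma_n=\{|y+\frac n2|<\frac12\}$, and $p=1$ in {\sc Lemma} \ref{lem:arch}.
Normalize $Q$ so that
$\pot Q(u)=\int\log\frac{|u-w|}{1+|w|}\,d\mu(w)$. Then (\ref{eq:W}) holds with
$\Omega(y)=\pi|y|$. The function $W$ is non-decreasing on $y\ge0$ and not
constant, so again no $\pot{T_n}$ is $-\infty$.

{\sc Proposition} \ref{pr:bound} and {\sc Lemmas} \ref{lem:triangle},
\ref{lem:step}, \ref{lem:children} and \ref{lem:typical} hold with the same
proofs. Suppose we know that all lengths are sound, and that all arches are
regular for almost every $u$. Then {\sc Theorem} \ref{th:order} holds with
$y_*=\infty$, and Section \ref{sec:strings} applies unchanged. A finite
translation invariant measure is zero, so $\rho_\infty=0$. It remains to prove
soundness and regularity.

(i) Since $|\mu|<\frac12$, the function $W$ is strictly increasing on $y\ge0$.
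So all lengths are sound by {\sc Lemma} \ref{lem:step}. If an arch is
irregular, {\sc Lemma} \ref{lem:children}(i) and its proof show that
$\min(V_k,V_l)$ decreases along its ancestors $(k,l)$. This contradicts
\begin{equation*}
V(u)\ge\log|u|-2|\mu|\log(1+|u|)\to\infty\qquad(|u|\to\infty).
\end{equation*}

(ii) As in Section \ref{sec:typical}, it suffices to take a typical sequence
and to prove soundness, regularity and $|\mu|=\frac12$. If $n\ge2$ is sound,
(\ref{eq:typical}) determines $\pot{T_n}$ on $0<\im u<1$. Its Riesz measure on
$\R$ is then $\frac{n+1}{2n}a_{n-1}-\frac{n-1}{2n}a_{n+1}\ne0$. Thus
$\lambda_{0,n+1}$ is not harmonic, and so it is positive. Since a child has
length $1$, the length $n+1$ is sound. By induction all lengths are sound.

By (\ref{eq:regular}) and (\ref{eq:typical}), an arch $(k,l)$ of length $n$
satisfies
\begin{equation}\label{eq:inout}
\begin{aligned}
\pot{Q_{l^-}/Q_{k^+}}&=\tfrac{n-1}{2n}\pot{\phi_l/\phi_k}&&\text{if regular},\\
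\pot{Q_{l^+}/Q_{k^-}}&=\tfrac{n+1}{2n}\pot{\phi_l/\phi_k}&&\text{if irregular}.
\end{aligned}
\end{equation}
Just above $\ell=\ell_{n,1}$ the pairs $(0,n)$, $(-1,n)$, $(-1,n+1)$ are
arches. Let $b_\alpha(x)$ be the upper normal derivative of $\pot{Q_\alpha}$
on $\ell$, taken in measure as in (P3). By mirror symmetry the absolutely
continuous part of $\mu_\alpha|_\ell$ has the density
$f_\alpha=(b_\alpha+b_{n-\alpha})/2\pi$. Put
\begin{equation*}
\varrho_n=\frac1{2(n+1)}\Bigl(\frac{a_n}n-\frac{a_{n+2}}{n+2}\Bigr)>0.
\end{equation*}
Let $E\subset\ell$ be a bounded measurable set. Suppose that at $u+i\delta$
the three arches are all regular, or all irregular, for $u\in E$ outside a set
whose length tends to zero as $\delta\downarrow0$. Differentiate the three
relations (\ref{eq:inout}), and add them with the coefficients $-1,2,-1$.
Almost everywhere on $E$ we get
\begin{equation}\label{eq:two}
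f_{0^+}-f_{0^-}=\varrho_n\ \text{ (regular)},\qquad
f_{(-1)^-}-f_{0^-}=\varrho_n\ \text{ (irregular)}.
\end{equation}

Suppose that a symmetric arch is irregular on a bounded subset $E$ of its
center line, of positive length. By (\ref{eq:regular}) and (P2) it remains
irregular just above $E$ in the sense described, and so do its ancestors. By
(\ref{eq:two}) the density of $\mu$ over $E$ then increases from line to line
along an infinite sequence of lines. This is impossible, since $\mu$ is
finite.

So all symmetric arches are regular almost everywhere on their center lines.
If one of our three arches is irregular at $u+i\delta$, then by {\sc Lemma}
\ref{lem:children}(i) the arch $(k,l)=(-2,n+2)$ has
$D_{k^-l^+}=\min(V_k,V_l)-\lambda_{k,l}$ there. By (P2) this occurs only on a
set of $u$ whose length tends to zero locally. Hence the first relation in
(\ref{eq:two}) holds on $\ell_{n,1}$ for every $n$. Thus $\mu$ dominates the
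measure formed by $n$-strings with center densities $\varrho_n$. That measure
has mass $\sum_n\frac1{(n+1)(n+2)}=\frac12$, so it equals $\mu$.

In particular $\mu$ is carried by the lines $y\in\frac12\Z$. So for $n\ge2$
the function $D_{0^-n^+}-V_n$ is harmonic on the upper half of $\Sigma_n$. It
vanishes wherever the parent of $(0,n)$ is regular, which happens on a set of
positive area. So it vanishes identically, and $(0,n)$ is regular there by
(\ref{eq:regular}). The lower half follows by symmetry, and arches of length
$1$ are regular because their parents are.
\end{proof}

\section{Discussion}\label{sec:discussion}

We have shown that the strings of Takahashi and Suzuki, and the equation for
their centers, follow from Baxter's equation (\ref{eq:TQ}) and the unitarity
of the fused Lax operators. The continued fraction of $\pi/\gamma$ enters only
through the arches, and no Diophantine condition is needed. The known
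non-string solutions \cite{DL,BVV,EKS} are compatible with our theorems,
because they involve $o(L)$ roots.

Three things are not proved here. First, we have excluded the roots of unity
$q\ne1$. There (\ref{eq:TQ}) need not determine $Q$. Second, for the XXX chain
with $M/L\to\frac12$ we have treated almost all eigenstates, but not every
one. Third, we have not counted the eigenstates with prescribed densities.
Their number should be governed by the Yang--Yang entropy, which would be the
thermodynamic counterpart of the combinatorial completeness in \cite{KL,KN}.

\appendix

\section{Potentials and zeros}\label{app}

\subsection{Standard facts}\label{app:facts}

For (P1) see \cite[Theorem 4.1.9]{H}. The facts (P2) and (P3) follow from the
mean value property and the Riesz decomposition. We normalize the Riesz
measure as $\Delta/2\pi$.

(P1) Let $F$ be a sequence of holomorphic functions on a domain, with
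$L^{-1}\log|F|$ locally bounded above. Along a subsequence, $L^{-1}\log|F|$
either tends to $-\infty$ locally uniformly, or converges in
$L^1_{\rm loc}$ and almost everywhere to a subharmonic function $\pot F$. In
the latter case the Riesz measure of $\pot F$ is the limit of $L^{-1}$ times
the counting measure of the zeros. On compact sets
$\limsup\sup L^{-1}\log|F|\le\sup\pot F$. The potential of a quotient is the
difference of the potentials.

(P2) An inequality between subharmonic functions that holds almost everywhere
holds everywhere. A subharmonic function $f$ is locally integrable on every
horizontal line, and $y\mapsto f(\,\cdot+iy)$ is continuous in
$L^1_{\rm loc}(\R)$.

(P3) On a horizontal line $\ell$, such an $f$ has one-sided normal derivatives
as distributions in $x$. Their difference is $2\pi$ times the Riesz measure on
$\ell$, and their mean is a locally integrable function. The one-sided
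difference quotients also converge locally in measure. The difference of those
limits is $2\pi$ times the density of the absolutely continuous part of the
Riesz measure on $\ell$.

\subsection{Two lemmas on zeros}

In both lemmas $J$ is a compact segment of a horizontal line $\ell$. The
sequences are holomorphic near $J$ and have potentials.

\begin{lemma}\label{lem:rouche}
Suppose $\pot{A-B}<\pot B$ almost everywhere on $J$. Let $\Xi_L$ be a tame
family of zeros of $A$ along $J$. For every $\varepsilon>0$ there is $c>0$
such that, for large $L$, all but $\varepsilon L$ elements of $\Xi_L$ can be
mapped injectively to zeros of $B$, counted with multiplicity, at distance
less than $e^{-cL}$.
\end{lemma}
\begin{proof}
By (P2) we also have $\pot{A-B}<\pot A$ almost everywhere on $J$. Let $a_r$
and $d_r$ be the means of $\pot A$ and $\pot{A-B}$ over circles of radius $r$.
If $\pot{A-B}\equiv-\infty$, take for $d_r$ a large negative constant. The
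corresponding means at finite $L$ converge uniformly near $J$. As
$r\downarrow0$ the circle means decrease to the potentials. So there is
$\delta>0$ such that, for all small $r$, the closed subset
$\{a_r-d_r\le3\delta\}$ of $J$ has length less than $\varepsilon$.

A disc of radius $s\ge1/L$ contains $O(Ls)$ elements of $\Xi_L$, and $A$ has
$O(L)$ zeros $w$ near $J$. Hence there are $O(L)$ pairs $(\xi,w)$ with
$\xi\in\Xi_L$ and $|\xi-w|\le2/L$. The sum of $\log^+(2r/|\xi-w|)$ over the
other pairs is $O(rL^2)$. Fix a small $r\le\varepsilon\delta$. Then all but
$O(\varepsilon L)$ of the $\xi$ satisfy the following three conditions:
\begin{gather*}
a_r-d_r>3\delta\ \text{ at the nearest point of }J,\qquad
\#\{w:|\xi-w|\le2/L\}\le1/\varepsilon,\\
\sum_{|\xi-w|>2/L}\log^+\frac{2r}{|\xi-w|}\le\delta L.
\end{gather*}

Put $c=\varepsilon\delta$. Let $z$ be within $1/L$ of such a $\xi$, and at
distance at least $e^{-cL}$ from every $w$. Jensen's formula and the mean
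value inequality give
\begin{equation*}
\log|A(z)|\ge L(a_r-2\delta-o(1))>L(d_r+o(1))\ge\log|A(z)-B(z)|.
\end{equation*}
Take the union of the discs of radius $e^{-cL}$ about the $w$. Its component
containing $\xi$ consists of at most $1/\varepsilon$ discs. By Rouch\'e's
theorem $A$ and $B$ have equally many zeros in it. It remains to decrease $c$
and rescale $\varepsilon$.
\end{proof}

\begin{lemma}\label{lem:winding}
Suppose that $\pot G$ has no Riesz mass on $\ell$, and that
$\partial_y\pot G$ does not change sign on $J$. Then $G\pm G^*$ has tame
families of zeros on $J$ whose sizes are at least
$\pi^{-1}\int_J|\partial_y\pot G|\,dx-\varepsilon$, for every
$\varepsilon>0$.
\end{lemma}
\begin{proof}
On $J$ write $G/G^*=e^{2i\theta}$ with $\theta$ real and smooth. Then
$\theta'=-\partial_y\log|G|$. Each zero of $G$ contributes to $\theta'$ a term
of $L^1$ norm at most $\pi$. The zeros near $\ell$ have small density, and the
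rest of $\theta'/L$ converges uniformly. So
$\theta'/L\to-\partial_y\pot G$ in $L^1(J)$.

The function $G\pm G^*$ vanishes where $\theta$ lies in a fixed coset of
$\pi\Z$. Let $x_1<x_2<\cdots$ be the points at which $\theta$ first reaches
the successive values of that coset, in the direction of its drift. There are
at least $L(\pi^{-1}\int_J|\partial_y\pot G|\,dx-o(1))$ of them, and $O(L)$ in
all. The intervals $[x_j,x_{j+1}]$ shorter than $1/(KL)$ have total length
$O(1/K)$, and $\int|\theta'|\ge\pi$ on each. By uniform integrability there
are at most $\varepsilon L$ of them when $K$ is large. Discard their left
ends.
\end{proof}

\end{document}
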